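\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\subjclass[2020]{37C20, 37D20, 37D25, 37E30, 37G25}

\title[Non-periodic first bifurcations]
{Non-periodic first bifurcations\\ and tangencies of Pesin manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the loss of hyperbolicity through orbits which are not asymptotic to periodic ones.
We prove that a generic smooth arc of area preserving diffeomorphisms of the two-torus, starting at an Anosov map with positive eigenvalues, can leave the Anosov maps only at a Kupka-Smale map.
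Hence no periodic, homoclinic or heteroclinic orbit bifurcates at the first bifurcation parameter.
We then prove a $C^\infty$ connecting lemma for Pesin manifolds, valid in any dimension:
an intersection between invariant manifolds of hyperbolic measures can be turned into an intersection, with the same defect of transversality, between those of periodic orbits.
No assumption is made on the recurrence of the intersection point.
It follows that $C^r$ structural stability, $2\le r\le\infty$, forces all such intersections to be transverse.
\end{abstract}

\maketitle

\section{introduction}
Consider an arc of diffeomorphisms which starts at a uniformly hyperbolic one, and stop it at the first parameter where the hyperbolicity fails. What has gone wrong there?
For the H\'enon family and for strongly dissipative H\'enon-like families the answer is a quadratic tangency between invariant manifolds of fixed saddles \cite{BS,CLR}.
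Takahasi's thermodynamic formalism at the first bifurcation \cite{Tak} rests on this description.
The description fits the classical picture, going back to Newhouse and Palis \cite{NP}, in which a generic first bifurcation is caused by a non-hyperbolic periodic orbit, or by a non-transverse intersection of invariant manifolds of periodic orbits.
In other words, the map at the first bifurcation is expected not to be \emph{Kupka-Smale}.

Other mechanisms are known on surfaces. First bifurcations through cubic tangencies were constructed in \cite{BDV,Enr}.
Horita, Muniz and Sabini \cite{HMS} constructed families in which the first bifurcation is Kupka-Smale with positive probability. See also \cite{LR}.
These results concern specially designed families, and leave open whether such bifurcations can be generic.
In this paper we show that for area preserving Anosov maps with positive eigenvalues they are the only generic ones.
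We then examine what a non-periodic tangency does to nearby maps.

Fix $A\in SL(2,\mathbb Z)$ with trace bigger than $2$, for instance $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
Let $\A$ denote the set of $C^\infty$ Anosov diffeomorphisms of $\T^2$ which are homotopic to $A$.
An \emph{arc} is a $C^\infty$ family $\{f_t\}_{t\in[0,1]}$ of diffeomorphisms of $\T^2$.
We say it \emph{leaves} $\A$ if $f_0\in\A$ and $f_t\notin\A$ for some $t$. Its \emph{first bifurcation parameter} is then
$$t^*=\min\{t\colon f_t\notin\A\}.$$
A property is \emph{generic} if it holds on a residual set for the $C^\infty$ topology.
Our first theorem excludes the H\'enon mechanism.

\begin{theorema}
If a generic arc leaves $\A$, then $f_{t^*}$ has a saddle-node periodic orbit, or else it is Kupka-Smale.
\end{theorema}

Saddle-nodes are familiar from the construction of derived-from-Anosov maps.
Their conservative counterparts, the saddle-centers, do occur in generic area preserving arcs. We show that they never come first.

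\begin{theoremb}
If a generic arc of area preserving diffeomorphisms leaves $\A$, then $f_{t^*}$ is Kupka-Smale.
For every $n\geq1$ it has the same number of points of period $n$ as $A$.
\end{theoremb}

Theorem B applies to an open set of arcs, for example those joining $A$ to a map with an elliptic fixed point.
By \cite{Man77} some nonzero tangent vector has a bounded orbit under $Df_{t^*}$.
Its base point can be neither periodic, homoclinic nor heteroclinic.

This raises the question of whether non-periodic tangencies form a separate obstruction to hyperbolicity, or are always accompanied by periodic ones for nearby maps.
Palis's density conjecture predicts the latter.
In the $C^1$ topology it was proved for surfaces by Pujals and Sambarino \cite{PS}, and the related stability conjecture was proved by Ma\~n\'e \cite{Man88}.
These proofs use perturbation lemmas which are not available in the $C^2$ topology.
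The difficulty is that a non-periodic orbit of tangency may return infinitely often to the support of any perturbation.
We overcome it for orbits which lie on Pesin manifolds.

Let $f$ be a $C^2$ diffeomorphism of a closed manifold $M$ of dimension $d\ge2$.
By a \emph{saddle measure} we mean an ergodic invariant probability whose Lyapunov exponents are nonzero and not all of the same sign.
Its \emph{index} is the number of negative exponents.
In Sect.\ref{charts} we attach to each saddle measure $\mu$ a set $R(\mu)$ of full measure, consisting of typical points in the sense of Pesin theory.
A \emph{connection from $\mu$ to $\nu$} is a non-periodic point
$$z\in W^u(x)\cap W^s(y),\qquad x\in R(\mu),\ y\in R(\nu).$$
Its \emph{defect} is the codimension of $T_zW^u(x)+T_zW^s(y)$. Periodic intersection points are automatically transverse (See Sect.\ref{charts}).
A hyperbolic periodic orbit $p$ is \emph{related} to $\mu$ if it has the same index, and for $\mu$-a.e.\ $x$ there are transverse intersections between $W^u(x)$ and $W^s(p)$, and between $W^s(x)$ and $W^u(p)$.
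Such orbits exist by Katok's closing lemma \cite{Kat}.
We write $p_g$ for the continuation of $p$.

\begin{theoremc}
Let $z_1,\dots,z_k$ be points with distinct orbits, where $z_i$ is a connection from $\mu_i$ to $\nu_i$.
Let $p_i$, $q_i$ be periodic orbits related to $\mu_i$, $\nu_i$ respectively.
Then there exists a diffeomorphism $\phi$, arbitrarily $C^\infty$ close to the identity and supported in an arbitrarily small neighborhood of $\{z_1,\dots,z_k\}$, with the following property.
For $g=\phi\circ f$ and every $i$, the manifolds $W^u(p_{i,g})$ and $W^s(q_{i,g})$ meet at a point near $z_i$ with the same defect as $z_i$.
One can take $\phi$ to preserve any given smooth volume.
\end{theoremc}

Neither dissipation nor domination is required, and the tangencies may be of any order.
The closest earlier result we know is that of Ures \cite{Ure}, who approximated H\'enon-like attractors by homoclinic tangencies.

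By Robinson's theorem \cite{Rob}, a $C^r$ structurally stable diffeomorphism is Kupka-Smale.
The next theorem extends the transversality in this statement from periodic orbits to all saddle measures.
It also confirms Palis's prediction for cycles between saddle measures.

\begin{theoremd}
Let $f$ be a $C^r$ diffeomorphism of $M$, $2\le r\le\infty$.
\begin{itemize}
\item[(a)] If $f$ is $C^r$ structurally stable, then every connection has defect zero.
\item[(b)] Let $\mu,\nu$ be saddle measures, possibly equal, with connections in both directions.
If their indices differ, then $f$ is a $C^r$ limit of diffeomorphisms with a heterodimensional cycle.
If their indices agree and one of the connections has positive defect, then $f$ is a $C^r$ limit of diffeomorphisms with a homoclinic tangency.
\end{itemize}
\end{theoremd}

These results fall short of the $C^r$ density and stability conjectures.
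The general obstruction to domination on surfaces is described by the critical set of \cite{CP}, and a critical point need not lie on Pesin manifolds.
In particular, we do not know whether the maps $f_{t^*}$ in Theorem B are always $C^\infty$ limits of maps with homoclinic tangencies.

Sect.2 contains the tools, and Sect.3 the proofs of the theorems.
For Theorems A and B we lift to the plane and look at the fibers of the semi-conjugacy to $A$.
Brouwer's theory shows that a new periodic point at $t^*$ has to be tied to an old saddle by an entire invariant branch.
Area preservation allows us to cut this tie while keeping the new point.
For Theorem C we show that returns to a small ball affect the position and the tangent space of a Pesin manifold with exponentially decreasing weights, so that the first passage dominates.
This is in the spirit of the transversality of summable critical points in dimension one (See e.g.\ \cite{Lev}).

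\section{Preliminaries}
Sect.\ref{generic}--\ref{cut} concern the torus, and Sect.\ref{charts}--\ref{move} concern general manifolds. The two parts are independent.

\subsection{Generic arcs}\label{generic}
A periodic point $x$ of least period $n$ is \emph{degenerate} if $1$ is an eigenvalue of $D_xf^n$.
The following properties are generic, both among all arcs \cite{Bru,NPT} and among area preserving arcs (See \cite{Mey}, and \cite{Add} for the adaptation of (G2)).

\begin{itemize}
\item[(G1)] If $x_0$ is a degenerate point of $f_{t_0}$ of least period $n$, then $0<t_0<1$, and near $(t_0,x_0)$ the equation $f_t^nx=x$ is regular and defines a curve on which $t$ has a nondegenerate extremum at $(t_0,x_0)$.
\item[(G2)] For every $t$, any non-transverse intersection between the stable and unstable manifolds of hyperbolic periodic points of $f_t$ is a quadratic tangency.
\end{itemize}

We call a pair $(t_0,x_0)$ as in (G1) a \emph{fold}.
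The point $x_0$ is then an isolated fixed point of $f_{t_0}^n$. Its fixed point index is zero, because it disappears on one side of $t_0$.
By the Implicit Function Theorem, a fold has a unique continuation which depends continuously on the arc.
For a generic arc in the space of all arcs, every fold is a saddle-node.

Let $\overline\A$ denote the closure of $\A$.
We say $f\in\overline\A$ is \emph{tame} if each degenerate point, of least period $n$ say, is an isolated fixed point of $f^n$ of index zero.
On an arc with (G1), every $f_t\in\overline\A$ is tame.

\subsection{Fibers of the semi-conjugacy}\label{fibers}
Let $\pi\colon\R^2\to\T^2$ be the projection, $f$ a diffeomorphism homotopic to $A$, and $\tilde f$ a lift.
By \cite{Fra70} there is a unique continuous map $H\colon\R^2\to\R^2$ such that $H-\id$ is $\mathbb Z^2$-periodic and $H\circ\tilde f=A\circ H$.
It is proper and onto, and depends continuously on $\tilde f$ in the uniform topology.
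If $f\in\A$, then $H$ is a homeomorphism \cite{Fra70,New}.

Let $P\in\R^2$ be such that $\pi P$ is periodic for $A$, of least period $n$.
Let $F$ be the lift of $f^n$ for which
$$H(Fx)-P=A^n(Hx-P),$$
and set $K=H^{-1}(P)$. We call $K$ a \emph{periodic fiber} and $F$ its \emph{return map}.
The set $K$ is compact and $F$-invariant, contains $\Fix F$, and projects injectively to $\T^2$.
The fixed points of $F$ project to points of least period $n$.
Any periodic point of $f$ lifts to a periodic point of the return map of some periodic fiber.
For $g$ close to $f$ we use the lift close to $\tilde f$, keep $P$, and write $H_g$, $F_g$, $K_g$.
Any neighborhood of $K$ contains $K_g$ when $g$ is close enough to $f$.

A \emph{branch} of a saddle $p$ is one of the four half-curves of $W^u(p)\setminus\{p\}$ and $W^s(p)\setminus\{p\}$.

\begin{lemma}\label{basic}
Let $f\in\overline\A$.
\begin{itemize}
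\item[(a)] Every fiber of $H$ is connected.
\item[(b)] $F$ has at most one nondegenerate fixed point. Such a point $p$ is a saddle with positive eigenvalues.
\item[(c)] $H$ maps $W^u(p)$ and $W^s(p)$ into the unstable and stable lines of $A$ through $P$ respectively, and is weakly monotone on each of them.
\item[(d)] If $K\neq\{p\}$, then $K$ contains a branch of $p$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $f_j\in\A$ with $f_j\to f$, and let $H_j$, $F_j$ be the corresponding maps.

Suppose $H^{-1}(y)$ is disconnected. Then there is a bounded open set $V$ which meets $H^{-1}(y)$, does not contain it, and satisfies $y\notin H(\partial V)$.
For any $\varepsilon>0$ and large $j$, the connected set $H_j^{-1}(B(y,\varepsilon))$ contains $H^{-1}(y)$, and so meets $\partial V$.
Letting $j\to\infty$ and then $\varepsilon\to0$ gives $y\in H(\partial V)$, a contradiction. This proves (a).

The map $F_j$ is conjugate to $A^n$. Hence it has exactly one fixed point, a saddle whose branches are invariant.
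Nondegenerate fixed points of $F$ persist for $F_j$. So there is at most one, and its eigenvalues are limits of numbers in $(0,1)$ and $(1,\infty)$ respectively.
They differ from $0$ and $1$, and (b) follows.

Compact arcs of $W^{u}(p)$ are limits of arcs of the unstable manifold of the fixed point of $F_j$, which $H_j$ maps homeomorphically onto the unstable line through $P$.
The same holds for $W^s(p)$. This gives (c).

If $K\neq\{p\}$, then by (a) the set $K\setminus\{p\}$ accumulates on $p$.
Either it meets the local stable manifold, or its forward iterates accumulate on a fundamental domain of the local unstable manifold.
In both cases the compact invariant set $K$ meets a branch $L$.
Then $H=P$ on a full orbit in $L$, and by (c), $H=P$ on all of $L$.
\end{proof}

We use the following form of Brouwer's lemma \cite[Proposition 1.3]{Fra88}:
\emph{if an orientation preserving homeomorphism of the plane has only isolated fixed points, and has a non wandering point which is not fixed, then it has a fixed point of positive index.}

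\begin{lemma}\label{brouwer}
Let $f\in\overline\A$, and assume that every degenerate fixed point of $F$ is isolated and of index zero.
Then $\Fix F$ is finite and contains exactly one nondegenerate point $p$. Every non wandering point of $F$ is fixed.
\end{lemma}

\begin{proof}
The set $\Fix F$ is compact and discrete. Since $F-A^n$ is bounded, the sum of the fixed point indices is that of $A^n$, namely $-1$.
So there is a nondegenerate fixed point. By Lemma \ref{basic}(b) it is unique and has index $-1$.
No fixed point has positive index, and Brouwer's lemma applies.
\end{proof}

In particular, if $f$ is tame then all its periodic points lift to fixed points of return maps.

\begin{prop}\label{KS}
Let $f\in\overline\A$ have no degenerate periodic point, and assume all tangencies between stable and unstable manifolds of its hyperbolic periodic points are quadratic.
Then $f$ is Kupka-Smale, and every periodic fiber is a single point.
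\end{prop}

\begin{proof}
By Lemma \ref{brouwer} every periodic point is a hyperbolic saddle, and the non wandering set of each return map $F$ is a single point $p$.
Hence every orbit in $K$ converges to $p$ in both directions of time.
If $K\neq\{p\}$, then by Lemma \ref{basic}(d) a whole branch consists of homoclinic points.
This is impossible: transverse intersections and quadratic tangencies between two compact arcs are finite in number, so there are only countably many homoclinic points.
Thus $K=\{p\}$.

Let $p,q\in\R^2$ be lifts of periodic points. Let $l^u$ be the unstable line of $A$ through $Hp$, and $l^s$ the stable line through $Hq$.
If $Hx\in l^s$, then $H(F^kx)\to Hq$, where $F$ is the return map of the fiber $\{q\}$.
Since $H$ is proper, $F^kx\to q$. Together with Lemma \ref{basic}(c) and the same argument for $p$, this yields
$$W^s(q)=H^{-1}(l^s),\qquad W^u(p)=H^{-1}(l^u).$$
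Both curves are properly embedded, because $H$ is monotone and unbounded along each branch.

Let $y$ be the intersection point of $l^u$ and $l^s$. Then $W^u(p)\cap W^s(q)=H^{-1}(y)$.
This set is connected and countable, so it is a single point $z$.
By monotonicity, $H$ sends the two components of $W^u(p)\setminus\{z\}$ to opposite sides of $l^s$.
Hence they cannot be joined by a path avoiding $W^s(q)$.
If $z$ were a quadratic tangency, they could be joined by such a path near $z$. So the intersection is transverse.
\end{proof}

\subsection{Detaching a degenerate point}\label{cut}
The next proposition is the only place where area preservation is used.

\begin{prop}\label{detach}
Let $f\in\overline\A$ be tame and area preserving, with a degenerate periodic orbit $O$.
Then there exists an area preserving diffeomorphism $\phi$, arbitrarily $C^\infty$ close to the identity and equal to the identity near $O$, such that $f\circ\phi\notin\overline\A$.
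\end{prop}

\begin{proof}
Lift a point of $O$ to a fixed point $q$ of the return map $F$ of a periodic fiber $K=H^{-1}(P)$.
Let $n$ be its period, and $p\neq q$ the saddle given by Lemma \ref{brouwer}.

Suppose the conclusion fails for all $\phi$ in a small open neighborhood $\mathcal V$ of the identity.
Let $\mathcal G$ be the set of maps $g=f\circ\phi$ such that $\phi\in\mathcal V$ preserves area, $\phi$ is the identity near the $f$-orbits of $\pi(\Fix F)$, and $\Fix F_g=\Fix F$.
Then $f\in\mathcal G\subset\overline\A$, and Lemmas \ref{basic} and \ref{brouwer} apply to $F_g$ for every $g\in\mathcal G$.
Choose $g\in\mathcal G$ which minimizes the number of branches of $p$ contained in $K_g$.
Since $q\in K_g$, Lemma \ref{basic}(d) gives at least one such branch $L$.

Let $N$ be the preimage under $H_g$ of a small closed disc centered at $P$. It is a compact neighborhood of $K_g$.
Since $\pi P$ has least period $n$, we can choose the disc so that $\pi|N$ is injective and $g^i(\pi N)\cap\pi N=\emptyset$ for $0<i<n$.
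Fix $w\in L$. By Lemma \ref{brouwer} there is an open disc $U\ni w$ whose iterates under $F_g$ are pairwise disjoint, with $\overline U\subset\operatorname{int}N\setminus\Fix F$.

The set of points whose forward $F_g$-orbit stays in $N$ has zero area.
Indeed, by Poincar\'e's theorem almost all of its points are recurrent, while only finitely many points are non wandering.
The same holds for backward orbits.
Hence there are points $w'\in U$ arbitrarily close to $w$ whose forward and backward orbits both leave $N$.

Assume $L$ is an unstable branch.
Take an area preserving diffeomorphism $\psi$ supported in $U$ with $\psi w=w'$, which tends to the identity in $C^\infty$ as $w'\to w$.
Regard it also as a map of $\T^2$, and put $g'=g\circ\psi$.
If $w'$ is close enough to $w$, then $g'\in\mathcal G$ and $K_{g'}\subset N$.
Moreover, every branch which is not contained in $K_g$ has a continuation which is not contained in $K_{g'}$, by the continuity of $g\mapsto H_g$.
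By the choice of $N$,
$$F_{g'}=F_g\circ\psi\quad\text{on }N.$$
The negative iterates of $w$ lie in $K_g\setminus U$, so $w$ belongs to the continuation of $L$.
On the other hand $F_{g'}^kw=F_g^kw'$ for $k\geq1$, up to and including the first time this orbit is outside of $N$.
Therefore $w\notin K_{g'}$, which contradicts the minimality of $g$.

If $L$ is a stable branch, take $\psi$ with $\psi w'=w$ instead. Then $w'$ belongs to the continuation of $L$.
If its backward $F_{g'}$-orbit stayed in $N$, it would coincide with its backward $F_g$-orbit, which does not stay in $N$.
So $w'\notin K_{g'}$, and we reach the same contradiction.
\end{proof}

\subsection{Lyapunov charts}\label{charts}
From now on $f$ is a $C^2$ diffeomorphism of $M$, and $d_0$, $d_1$ denote the $C^0$ and $C^1$ distances.
Let $\nu$ be a saddle measure of index $s$, and $u=d-s$.
Let $D^u$, $D^s$ be the closed unit balls of $\R^u$, $\R^s$, and use the maximum of the two norms on $\R^u\times\R^s$.

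We recall the Lyapunov charts of Pesin theory \cite{BP,Kat,KM}, rescaled to unit size.
There exists $\lambda\in(0,1)$ such that for any small $\sigma>0$ there are an invariant set $R$ of full measure, a measurable function $\ell\colon R\to[1,\infty)$ with $\ell(f^{\pm1}y)\le\lambda^{-1/10}\ell(y)$, and charts $\Psi_y$, $y\in R$, with $\Psi_y(0)=y$ and the following properties.

\begin{itemize}
\item[(P1)] On $D^u\times D^s$ we have $F_y:=\Psi_{fy}^{-1}\circ f\circ\Psi_y=(A_y,B_y)+h_y$, where $A_y$, $B_y$ are linear maps of $\R^u$, $\R^s$ with $\|A_y^{-1}\|,\|B_y\|\le\lambda^2$, and $h_y(0)=0$, $\|Dh_y\|\le\sigma$, $\|D^2h_y\|\le\ell(y)$.

\item[(P2)] Let $g=\phi\circ f$ with $d_1(\phi,\id)\le\sigma/\ell(y)$. Then $G_y:=\Psi_{fy}^{-1}\circ g\circ\Psi_y$ is defined on $D^u\times D^s$, and $\|G_y-F_y\|_{C^i}\le\ell(y)d_i(\phi,\id)$ for $i=0,1$.

\item[(P3)] Call the graph of a $C^1$ map $\gamma\colon D^s\to\R^u$ \emph{admissible} if $|\gamma|\le1/2$ and $\|D\gamma\|\le1$.
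The preimage of an admissible graph under $F_y$ or $G_y$ is admissible.
There are admissible graphs $V_y\ni0$ with $F_yV_y\subset V_{fy}$, and $W^s(y)=\bigcup_{k\ge0}f^{-k}\Psi_{f^ky}(V_{f^ky})$.
\end{itemize}

We fix $\sigma$, small in terms of $\lambda$ only.

Let $q$ be a periodic orbit related to $\nu$.
Let $Z_j$ be the set of $y\in R$ such that, whenever $d_1(\phi,\id)\le1/j$, the manifold $W^s(q_g)$ contains the $\Psi_y$-image of an admissible graph which depends continuously on $\phi$.
For almost every $y$, $W^s(q)$ meets $W^u(y)$ transversely.
By the Inclination Lemma in the charts, it contains at some $f^{-k}y$ a graph which crosses the chart and satisfies the inequalities in (P3) strictly. Such a graph persists under small perturbations.
Hence $\nu(Z_j)>0$ for some $j$, and we put $Z(q)=Z_j$.

We define $R(\nu)$ to be the set of $y\in R\cap\operatorname{supp}\nu$ which are generic for $\nu$, visit each of the countably many sets $Z(q)$ with a positive limiting frequency, and have the corresponding properties for $f^{-1}$.
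By the Ergodic Theorem it has full measure.

If $x\in R(\mu)$, $y\in R(\nu)$ and $z\in W^u(x)\cap W^s(y)$ is periodic, then $\mu=\nu$ is the measure on the orbit of $z$, and $x=y=z$.
So such an intersection is transverse.

\subsection{Displacement of a Pesin manifold}\label{move}
The next proposition replaces a Pesin manifold by the stable manifold of a periodic orbit of the perturbed map.
Its point is that both errors are small in comparison with the size of the perturbation.

\begin{prop}\label{displace}
Let $y\in R(\nu)$, $z\in W^s(y)$, and let $q$ be related to $\nu$. There exist $C,m_0>0$ with the following property.
Let $m\geq m_0$, $\rho\in(0,1)$, and let $U$ be a compact set which does not contain $fz,\dots,f^mz$.
If $\delta>0$ is sufficiently small, then to each diffeomorphism $\phi$ supported in $U$ with
$$d_0(\phi,\id)\le\rho\delta,\qquad d_1(\phi,\id)\le\delta$$
one can assign a point $\zeta\in W^s(q_g)$, where $g=\phi\circ f$, such that $\zeta$ and $T_\zeta W^s(q_g)$ depend continuously on $\phi$, and:
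\begin{itemize}
\item[(a)] $\operatorname{dist}(\zeta,z)\le C(\lambda^{m/2}\rho+\sqrt\delta)\,\delta$;
\item[(b)] $\operatorname{dist}(T_\zeta W^s(q_g),T_zW^s(y))\le C(\lambda^{m/2}+\rho+\sqrt\delta)\,\delta$.
\end{itemize}
\end{prop}

\begin{proof}
Below, $C$ denotes constants which are independent of $m,\rho,U,\delta,\phi$.
We first treat the case $z\in\Psi_y(V_y)$.
Objects at $f^ky$ are given the subscript $k$. Thus $\ell_k\le C\lambda^{-k/10}$.

The visits of $y$ to $Z(q)$ have a positive limiting frequency. So for each small $\delta$ there is an integer $n$ with
$$f^ny\in Z(q),\qquad \delta^4\le\lambda^n\le\delta^3.$$
For $k\le n$ we have $\ell_k\delta\le C\delta^{3/5}\le\sigma$, and (P2) applies.
Let $V'_n$ be the admissible graph contained in $W^s(q_g)$, and put $V'_k=G_k^{-1}V'_{k+1}$ for $0\le k<n$.
Let $z_k=\Psi_k^{-1}(f^kz)\in V_k$.
Let $\zeta_0$ be the point of $V'_0$ with the same $\R^s$-coordinate as $z_0$, and $\zeta_{k+1}=G_k\zeta_k\in V'_{k+1}$.
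Put $\zeta=\Psi_0\zeta_0$. Since $n$ does not depend on $\phi$, the continuity is clear.

Write $\xi_k=\zeta_k-z_k=(\xi_k^u,\xi_k^s)$ and $e_k=|G_k\zeta_k-F_k\zeta_k|$, so that $e_k\le\ell_k\rho\delta$.
We have $\xi_0^s=0$ and $|\xi_n|\le2$. By (P1),
\begin{align*}
|\xi_k^s|&\le\sum_{j<k}\lambda^{2(k-1-j)}(\sigma|\xi_j|+e_j),\\
|\xi_k^u|&\le2\lambda^{2(n-k)}+\sum_{k\le j<n}\lambda^{2(j+1-k)}(\sigma|\xi_j|+e_j).
\end{align*}
Set $w_k=\lambda^{n-k}+\sum_{j<n}\lambda^{|k-j|}e_j$ and $Q=\max_{k\le n}|\xi_k|/w_k$.
Since $w_j\le\lambda^{-|j-k|}w_k$, the two inequalities give $Q\le C_\lambda(1+\sigma Q)$, where $C_\lambda$ depends only on $\lambda$.
As $\sigma$ is small, $|\xi_k|\le Cw_k$. In particular
\begin{equation}\label{xi}
|\xi_k|\le C(\lambda^{n-k}+\lambda^{-k/10}\rho\delta).
\end{equation}
For small $\delta$, \eqref{xi} shows that $f(\Psi_k\zeta_k)\notin U$ for $0\le k<m$. Hence $G_k=F_k$ near $\zeta_k$ for these $k$. Therefore
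$$|\xi_0|\le Cw_0\le C\Big(\lambda^n+\rho\delta\sum_{j\geq m}\lambda^{9j/10}\Big)\le C(\delta^3+\lambda^{m/2}\rho\delta),$$
which gives (a).

Let $S_k,S'_k\colon\R^s\to\R^u$ be the linear maps whose graphs are $T_{z_k}V_k$ and $T_{\zeta_k}V'_k$. Their norms are at most $1$.
If $D_{z_k}F_k=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ in block form, then $S_k=(a-S_{k+1}c)^{-1}(S_{k+1}e-b)$.
The same formula relates $S'_k$, $S'_{k+1}$ and $D_{\zeta_k}G_k$. By (P1) and (P2),
$$\|S'_k-S_k\|\le\lambda\|S'_{k+1}-S_{k+1}\|+C\|D_{\zeta_k}G_k-D_{z_k}F_k\|.$$
The last norm is at most $\ell_k|\xi_k|$ if $k<m$, and at most $\ell_k(|\xi_k|+\delta)$ in general.
Iterating and using \eqref{xi} we obtain
\begin{align*}
\|S'_0-S_0\|&\le2\lambda^n+C\sum_{k<n}\lambda^{9k/10}|\xi_k|+C\delta\sum_{k\geq m}\lambda^{9k/10}\\
&\le C(\lambda^{9n/10}+\rho\delta+\lambda^{m/2}\delta).
\end{align*}
Since $\lambda^{9n/10}\le\delta^{3/2}$, this and (a) give (b).

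For a general $z$, (P3) gives $k_0$ with $f^{k_0}z\in\Psi_{k_0}(V_{k_0})$.
Take $m_0>k_0$, and apply the first case to $f^{k_0}z$ with $m-k_0$ in place of $m$.
Then pull the result back by $g^{-k_0}$, which coincides near $f^{k_0}z$ with the fixed $C^2$ map $f^{-k_0}$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Absence of tangencies at the first bifurcation}
We begin with arbitrary arcs.
\medskip

\noindent{\it Proof of Theorem A.}
Take an arc which leaves $\A$, satisfies (G1) and (G2), and whose folds are saddle-nodes. We have $f_{t^*}\in\overline\A$.
If this map has a degenerate periodic point, then it has a saddle-node.
Otherwise it is Kupka-Smale by (G2) and Proposition \ref{KS}. \qed

\subsection{Absence of saddle-centers at the first bifurcation}
In this subsection all arcs preserve area.
\medskip

\noindent{\it Proof of Theorem B.}
The space of arcs is second countable, and folds have locally unique continuations.
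Hence there are countably many open sets $\mathcal O_i$ of arcs, each with a continuous choice $(\tau_i,x_i)$ of a fold, such that every fold of every arc is among these choices.
Let $\mathcal Z_i$ be the set of arcs in $\mathcal O_i$ with $f_{\tau_i}\in\overline\A$. It is closed in $\mathcal O_i$.

We claim that $\mathcal Z_i$ has empty interior. Otherwise its interior contains an arc $\{f_t\}$ satisfying (G1).
The map $f_{\tau_i}$ is tame. Apply Proposition \ref{detach} to it and to the orbit of $x_i$.
The arc $\{f_t\circ\phi\}$ is arbitrarily close to $\{f_t\}$. It has the same fold $(\tau_i,x_i)$, because $\phi$ is the identity near the orbit of $x_i$.
But $f_{\tau_i}\circ\phi\notin\overline\A$, so this arc is not in $\mathcal Z_i$. This contradiction proves the claim.

A generic arc therefore satisfies (G1), (G2) and belongs to none of the $\mathcal Z_i$.
If it leaves $\A$, then $f_{t^*}\in\overline\A$ has no degenerate periodic point.
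By Proposition \ref{KS} it is Kupka-Smale, and $H$ induces a period preserving bijection between its periodic points and those of $A$. \qed

\subsection{The connecting lemma}
We now solve for a perturbation which compensates the two displacements given by Proposition \ref{displace}.
\medskip

\noindent{\it Proof of Theorem C.}
Consider first one connection $z\in W^u(x)\cap W^s(y)$, with periodic orbits $p$ and $q$.
Take local coordinates in which $z=0$ and the given volume is the Lebesgue measure.
Put $E^-=T_zW^u(x)$ and $E^+=T_zW^s(y)$.

For $a\in\R^d$ and a matrix $B$ with trace zero, let $X_{a,B}$ be a smooth divergence free vector field which is supported in $\{|w|\le2\}$, equals $a+Bw$ on $\{|w|\le1\}$, and depends linearly on $(a,B)$.
It is obtained by cutting off a primitive of the closed $(d-1)$-form associated with $a+Bw$.
Let $\phi=\phi_{a,B}$ be the time-one map of the vector field $\rho X_{a,B}(w/\rho)$.
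There is a constant $c>0$, independent of small $\rho$ and $\delta$, such that for $(a,B)$ in
$$\Theta=\{(a,B)\colon|a|\le c\delta,\ \|B\|\le c\delta,\ \operatorname{tr}B=0\}$$
we have $d_0(\phi^{\pm1},\id)\le\rho\delta$ and $d_1(\phi^{\pm1},\id)\le\delta$. On $\{|w|\le\rho/2\}$,
\begin{equation}\label{affine}
\phi(w)=e^Bw+\rho J(B)a,\qquad J(B)=\int_0^1e^{tB}dt.
\end{equation}

We choose $m$ large, then $\rho$ small, and then $\delta$ small.
Since $z$ is not periodic, we can take $\rho$ so that $U=\{|w|\le2\rho\}$ contains no $f^jz$ with $0<|j|\le m$, and misses the orbits $p$ and $q$.

Proposition \ref{displace} gives a point $\zeta^+\in W^s(q_g)$ with tangent space $T^+$.
Apply it also to $f^{-1}$ and $\phi^{-1}$.
The resulting map $\phi^{-1}\circ f^{-1}$ equals $\phi^{-1}\circ g^{-1}\circ\phi$, so we get a point $\zeta^-\in\phi^{-1}W^u(p_g)$ with tangent space $T^-$.
Write $T^\pm$ as the graph of a linear map from $E^\pm$ to its orthogonal complement.
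Let $L^\pm$ be the corresponding shear, which fixes that complement pointwise and maps $E^\pm$ onto $T^\pm$.
It has determinant one and depends continuously on $(a,B)$.
Given $\varepsilon>0$, Proposition \ref{displace} and the order of our choices ensure that, throughout $\Theta$,
\begin{equation}\label{small}
|\zeta^\pm|\le\varepsilon\rho\delta,\qquad\|L^\pm-I\|\le\varepsilon\delta.
\end{equation}

Define a continuous map on $\Theta$ by
$$(a,B)\mapsto\Big(\rho^{-1}J(B)^{-1}(\zeta^+-e^B\zeta^-),\ \log\big(L^+(L^-)^{-1}\big)\Big).$$
Its second component has trace zero. By \eqref{small} it maps $\Theta$ into itself if $\varepsilon\le c/10$.
By Brouwer's Fixed Point Theorem it has a fixed point, and there \eqref{affine} gives
$$\phi(\zeta^-)=\zeta^+,\qquad D_{\zeta^-}\phi\,(T^-)=e^BL^-E^-=L^+E^-.$$
Thus $W^u(p_g)$ and $W^s(q_g)$ meet at $\zeta^+$ with tangent spaces $L^+E^-$ and $L^+E^+$. The defect is that of $z$.
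With $\rho$ fixed, $\phi$ tends to the identity in $C^\infty$ as $\delta\to0$.

For several connections, use disjoint balls of radius $2\rho$ around the $z_i$.
Since the orbits are distinct and not periodic, for small $\rho$ the union $U$ of these balls contains no $f^jz_i$ with $0<|j|\le m$.
Let $\phi$ be the composition of the maps $\phi_{a_i,B_i}$.
Proposition \ref{displace} applies at each $z_i$ with this $U$, and the same fixed point argument works on $\Theta^k$. \qed

\subsection{Stability and cycles}
It remains to combine Theorem C with classical facts on periodic orbits.
\medskip

\noindent{\it Proof of Theorem D.}
The $C^r$ structurally stable diffeomorphisms form an open set, and they are Kupka-Smale \cite{Rob}.
If $f$ has a connection with positive defect, then Theorem C gives $C^r$ small perturbations which are not Kupka-Smale. This proves (a).

If $\mu=\nu$, then (b) follows from Theorem C with $p=q$. Let $\mu\neq\nu$.
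The two connections have distinct orbits, because their forward orbits equidistribute to different measures.
Let $p$, $q$ be related to $\mu$, $\nu$.
Theorem C gives $g$ arbitrarily close to $f$ for which $W^u(p_g)$ meets $W^s(q_g)$ and $W^u(q_g)$ meets $W^s(p_g)$, with the original defects.
If the indices differ, this is a heterodimensional cycle.

Suppose the indices agree and, say, the first intersection is not transverse. If $p=q$ we are done.
Otherwise each of the two heteroclinic points is isolated in the closure of the union of their orbits, so they can be perturbed independently.
A local perturbation makes the second intersection transverse.
By the Inclination Lemma, $W^s(p_g)$ then contains discs which converge in $C^1$ to a disc of $W^s(q_g)$ around the first intersection point.
These discs can be chosen so that their positive iterates avoid a fixed neighborhood of that point.
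A perturbation of the form \eqref{affine} in this neighborhood makes $W^u(p_g)$ tangent to one of them, and its $C^\infty$ size tends to zero as the discs converge. \qed

\end{document}
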